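\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title{The maximal number of pencils on a smooth curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $C$ be a smooth projective curve over an algebraically closed field. We prove that the scheme $G^1_d$ of pencils of degree $d$ on $C$ has at most $\frac1d\binom{2d-2}{d-1}$ irreducible components, whatever the genus of $C$ and however special $C$ is. Hence Castelnuovo's count for the general curve of genus $2d-2$ is the largest finite number of gonality pencils that a $d$-gonal curve can carry. For $d\geq 3$ it is attained in no other genus. The main step is to show that the components of $G^1_d$ remain distinguished varieties, in the sense of intersection theory, when a suitable number of base points is added. We also bound the number of components of $W^r_d$ independently of the genus, with a growth rate that is asymptotically optimal as $r\to\infty$.
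\end{abstract}

\section{Introduction}

Let $C$ be a smooth projective curve of genus $g$ over an algebraically closed field $k$ of arbitrary characteristic. A \emph{pencil} of degree $d\geq 1$ on $C$ is a pair $(L,V)$, where $L$ is a line bundle of degree $d$ and $V\subset H^0(C,L)$ is a two-dimensional subspace. These pairs are parametrized by a projective scheme $G^1_d$. The pencils without base points correspond to the morphisms $C\to\PP^1$ of degree $d$, up to automorphisms of $\PP^1$. The \emph{gonality} of $C$ is the least $d$ for which $G^1_d\neq\emptyset$, and the pencils of that degree are called \emph{gonality pencils}.

A general curve of genus $2d-2$ has gonality $d$, and its number of gonality pencils is the Catalan number
$$u_d=\frac1d\binom{2d-2}{d-1}.$$
This count goes back to Castelnuovo; see \cite{KL,GH} for proofs and \cite{Vogt} for an account that includes positive characteristic. For $g>2d-2$, a general complex $d$-gonal curve has a single gonality pencil \cite{AC}, but special curves can have more. Accola \cite{Accola} bounded the genus of a curve with several independent pencils. Coppens \cite{Cop89,Cop00} studied the possible numbers of pencils, mainly when $g$ is large compared with $d$, and Keneshlou and Schreyer \cite{KS} did so for $(g,d)=(11,6)$. A complex curve that is non-degenerate with respect to its Newton polygon has either infinitely many gonality pencils or at most four \cite{CC}. Kemeny \cite{Kemeny} showed that, under transversality hypotheses, the number of gonality pencils can be read off from a Betti number of the canonical curve, and he points out that it is difficult to decide which numbers occur.

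This leads to the following question: how large can the number of gonality pencils of a $d$-gonal curve be, if it is finite? More generally, how many irreducible components can $G^1_d$ have? For $g>2d-2$ the expected dimension of $G^1_d$ is negative, so the usual enumerative formulas do not apply to it.

There is one situation in which they can be applied indirectly. Put $c=g-2d+2\geq 0$ and suppose that $W^1_{d+c}$ has the expected dimension $c$, as it does under Aprodu's linear growth condition \cite{Aprodu}. Then each gonality pencil $A$ gives a component $A+W_c$ of $W^1_{d+c}$. The class of $W^1_{d+c}$ is $u_d$ times that of $W_c$, so there are at most $u_d$ gonality pencils. Such comparisons of classes are classical (see the exercises to \cite[Ch.~VIII]{ACGH}), and this case may well be known to experts. Without the hypothesis, however, the varieties $A+W_c$ may lie in components of larger dimension, and the comparison gives nothing.

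In this paper we answer both questions for all curves: $G^1_d$ has at most $u_d$ irreducible components. More precisely, we show that
$$\sum_Z 2^{-b(Z)}\deg Z\leq u_d,$$
where $Z$ runs over the components, $\deg Z$ is a natural Pl\"ucker degree, $b(Z)$ is the number of base points of a general member of $Z$, and every term is a positive integer; see Theorem~\ref{thm_main} in Section~\ref{sec_pencils}. For $d\geq3$, a curve with $u_d$ isolated pencils has genus $2d-2$ (Theorem~\ref{thm_equality}). As applications, we extend Goldberg's bound \cite{Goldberg} on the number of rational functions with given critical points to curves of every genus, and we give an optimal bound for the degree of a field of definition of a gonality map. Section~\ref{sec_higher} treats $W^r_d$ for all $r$; there we obtain an upper bound but not the exact maximum. The proofs use the decomposition of an intersection class along distinguished varieties, due to Fulton and MacPherson \cite{Fulton}. The new ingredient is the behaviour of these varieties under the addition of base points (see Section~\ref{sec_dist}).

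\medskip
\textbf{Notations.} Varieties are irreducible. We write $C_m$ for the $m$-th symmetric power of $C$, and $G^r_d$ and $W^r_d\subset\Pic^d(C)$ for the Brill--Noether schemes of \cite[Ch.~IV]{ACGH}. We put $W_m=W^0_m$ and $\rho(r,d)=g-(r+1)(g-d+r)$. If $\xi$ is a linear series and $P$ an effective divisor, then $\xi+P$ is obtained by adding $P$ to the base locus of $\xi$. The class of a theta divisor, and any pull-back of it, is denoted by $\theta$. The number of standard Young tableaux of shape $\lambda$ is $f^\lambda$, so that $u_d=f^{(d-1,d-1)}$. The facts that we quote from \cite{ACGH} hold in every characteristic, with classes taken up to numerical equivalence; compare \cite{KL}.

\section{Distinguished varieties of linear series}\label{sec_dist}

\subsection{Definition}

Let $X$ be a smooth projective variety, let $\sigma$ be a section of a vector bundle $E$ on $X$, and let $G$ be its zero scheme. The normal cone of $G$ in $X$ is a closed subcone $\Gamma(\sigma)\subset E|_G$ of pure dimension $\dim X$. Let $\Gamma_i$ be its irreducible components and $m_i\geq1$ their multiplicities. The images of the $\Gamma_i$ in $G$ are closed, and are called the \emph{distinguished varieties} of $G$. They include the irreducible components of $G$. By \cite[\S6.1 and \S14.1]{Fulton} we have
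\begin{equation}\label{eq_decomp}
c_{\mathrm{top}}(E)\cap[X]=\sum_i m_i\,0^![\Gamma_i]
\end{equation}
in the Chow group of $X$, where $0^!$ denotes intersection with the zero section.

\begin{definition}
For a point $y\in G$ we put $\delta(y)=\dim X-\dim\Gamma(\sigma)_y$.
\end{definition}

Thus $\dim X-\delta(y)$ is the analytic spread of the ideal of $G$ at $y$. We collect some standard properties.

\begin{lemma}\label{lem_basic}
\begin{enumerate}
\item[(a)] The number $\delta(y)$ depends only on the scheme $G$ and the point $y$.
\item[(b)] For every integer $m$, the set $\{y\in G\mid\delta(y)\leq m\}$ is closed.
\item[(c)] A subvariety $Y\subset G$ is distinguished if and only if $\delta(y)\leq\dim Y$ for all $y\in Y$.
\item[(d)] A homomorphism of vector bundles $\varphi:E\to E'$ maps $\Gamma(\sigma)$ into $\Gamma(\varphi\circ\sigma)$.
\item[(e)] Each $\Gamma_i$ is stable under translation by the image of $d\sigma:T_X|_G\to E|_G$.
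\end{enumerate}
\end{lemma}

\begin{proof}
Given a second embedding $G\subset X'$ in a smooth variety, the normal cone of $G$ in $X\times X'$ is an extension of the normal cone in $X$ by $T_{X'}|_G$ \cite[Example~4.2.6]{Fulton}. This gives (a). Every component of a fibre of a cone contains the origin, so (b) follows from the semicontinuity of fibre dimensions along the zero section.

If $\Gamma_i$ has image $Y$, then its fibres have dimension at least $\dim X-\dim Y$. Conversely, if all fibres of $\Gamma(\sigma)$ over $Y$ are that large, then $\Gamma(\sigma)|_Y$ has a component of dimension at least $\dim X$ which dominates $Y$. This is one of the $\Gamma_i$, proving (c).

In (d), the ideal $I'$ of the zero scheme of $\varphi\circ\sigma$ is contained in the ideal $I$ of $G$. The resulting map $\bigoplus I'^n/I'^{n+1}\to\bigoplus I^n/I^{n+1}$ is compatible with $\operatorname{Sym}\varphi^\vee$, as required. Finally, (e) holds for the whole cone by \cite[Lemma~3.2]{BF}. It then holds for each $\Gamma_i$, because $T_X\times_X\Gamma_i$ is irreducible.
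\end{proof}

To estimate the terms of \eqref{eq_decomp} we use a variant of the positivity theorems in \cite[\S12.1]{Fulton}.

\begin{lemma}\label{lem_pos}
Let $E$ be a vector bundle on a projective variety $Y$, and let $\Gamma\subset E$ be an irreducible closed cone of dimension $\rk E+\ell$, with $\ell\geq0$, which maps onto $Y$. Let $h$ be a nef divisor class and let $\psi:E\to\cR$ be a surjection onto a coherent sheaf. Assume that
\begin{enumerate}
\item[(i)] $\cR$ is a quotient of a direct sum $F$ of line bundles numerically equivalent to $h$,
\item[(ii)] for general $y\in Y$, the fibre $\Gamma_y$ is stable under translation by the kernel of $E_y\to\cR\otimes k(y)$.
\end{enumerate}
Then for every product $\alpha$ of $\ell$ nef divisor classes we have
$$\alpha\cdot0^![\Gamma]\geq\alpha\cdot h^{\dim Y-\ell}\cdot[Y]\geq 0.$$
\end{lemma}

\begin{proof}
We may pass to a birational model of $Y$, replacing $\Gamma$ by its strict transform and $\cR$ by its pull-back modulo torsion. So we can assume that $\cR$ is locally free. By (ii), $\Gamma$ is the inverse image of a cone in $\cR$. Since $0^!$ is inverse to flat pull-back, it does not change when we replace $\Gamma$ by this cone, and then by its inverse image in $F$. Hence we may assume that $E=F$. After adding a summand to $F$, we may also assume that the dimension $a$ of the general fibre of $\Gamma$ is positive.

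Put $n=\rk F$, so that $1\leq a\leq n$ and $n-a=\dim Y-\ell$. Let $q:\PP(F)\to Y$ be the bundle of lines in $F$ and put $v=c_1(\cO(1))+h$. This class is nef, because on each curve in $\PP(F)$ some summand of $F^\vee$ maps non-trivially to $\cO(1)$. Numerically,
$$c(F/\cO(-1))=\frac{(1+h)^n}{1+h-v}=\sum_{j\geq0}v^j(1+h)^{n-1-j}.$$
The expression of $0^![\Gamma]$ in terms of the Segre class of $\Gamma$ \cite[Examples~4.1.2 and~4.1.8]{Fulton} therefore gives
$$\alpha\cdot0^![\Gamma]=\alpha\cdot c_{n-1}(F/\cO(-1))\cdot[\PP(\Gamma)]=\sum_{j=0}^{n-1}\alpha\cdot v^jh^{n-1-j}\cdot[\PP(\Gamma)].$$
All terms are non-negative. The term with $j=a-1$ gives the inequality, since $q_*(v^{a-1}\cdot[\PP(\Gamma)])$ is a positive integer multiple of $[Y]$.
\end{proof}

In particular, if $E$ itself is a quotient of a direct sum of numerically trivial line bundles, then $\alpha\cdot0^![\Gamma]\geq0$ for every $\Gamma$: take $\cR=E$ and $h=0$.

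\subsection{Linear series as zero schemes}\label{subsec_setup}

We recall the construction of \cite[Ch.~IV, \S3]{ACGH}. Fix a point $p_0\in C$. In every degree, let $\cL$ be the Poincar\'e bundle that is trivial along $p_0$. Its restriction $\cL_p$ along any point $p\in C$ is then numerically trivial. We write $\pi$ for projections along $C$, and $\cV$ for the universal bundle of rank $r+1$ on $G^r_d$. Evaluation at $p$ is a section of $\cV^\vee\otimes\cL_p$. Evaluation at $d+1$ distinct points is injective on each fibre of $\cV$, so $\cV^\vee$ is a quotient of a direct sum of numerically trivial line bundles.

Let $S$ be a set of $e$ distinct points of $C$, with $d+e\geq2g+r$. Then $X=G^r_{d+e}$ is the Grassmann bundle of $(r+1)$-dimensional subspaces of the vector bundle $\cE=\pi_*\cL$ on $\Pic^{d+e}(C)$. The map $\xi\mapsto\xi+S$ identifies the scheme $G^r_d$ with the zero scheme of the evaluation section $\sigma_S$ of
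$$E_S=\bigoplus_{p\in S}\cV^\vee\otimes\cL_p.$$
We have $\dim X-\rk E_S=\rho(r,d)$. At a point $(L,V)\in G^r_d$ there is a surjective coboundary map
\begin{equation}\label{eq_cobound}
E_S|_{(L,V)}=V^\vee\otimes H^0(L(S)|_S)\longrightarrow V^\vee\otimes H^1(L).
\end{equation}
The image of $d\sigma_S$ is the inverse image under \eqref{eq_cobound} of the image of the cup product map $H^1(\cO_C)\to V^\vee\otimes H^1(L)$; see \cite[Ch.~IV, \S4]{ACGH}.

Let $x$ be the class of the ample divisor $p_0+C_{m-1}$ on $C_m$. The bundle of lines in $\cE$ is $C_{d+e}$, with $\cO(1)$ of class $x$. So $\cE^\vee$ is ample \cite[Ch.~VII, \S2]{ACGH}, and so are its exterior powers \cite{Barton}. By the Pl\"ucker embedding, the class $t=c_1(\cV^\vee)$ is ample on $X$, and hence on $G^r_d$.

\begin{definition}
The \emph{degree} of a subvariety $Z\subset G^r_d$ is the positive integer $\deg Z=t^{\dim Z}\cdot[Z]$.
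\end{definition}

For $C=\PP^1$ this is the usual degree of a subvariety of a Grassmannian.

We need two classical formulas; see \cite[Ch.~VII and VIII]{ACGH} and \cite[\S14.2 and Example~14.4.5]{Fulton}. The first is Poincar\'e's formula $[W_{g-j}]=\theta^j/j!$, which gives
\begin{equation}\label{eq_poincare}
\theta^cx^{b}\cdot[C_{b+c}]=\frac{g!}{(g-c)!}\qquad(0\leq c\leq g).
\end{equation}
For the second, let $\nu=(\nu_0,\ldots,\nu_r)$ be a partition and let $s_\nu(\cV^\vee)$ be the corresponding Schur polynomial in the Chern roots of $\cV^\vee$. Put $\lambda_i=\nu_i-(d+e-g-r)$ and $|\lambda|=\sum\lambda_i$, and assume that $0\leq|\lambda|\leq g$. Since $c(\cE)=\exp(-\theta)$, the Gysin formula for Grassmann bundles yields
\begin{equation}\label{eq_schur}
\theta^{g-|\lambda|}s_\nu(\cV^\vee)\cdot[X]=g!\,\det\left(\frac1{(\lambda_i-i+j)!}\right)_{0\leq i,j\leq r}=\frac{g!}{|\lambda|!}\,f^\lambda,
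\end{equation}
where $f^\lambda=0$ if $\lambda_r<0$.

\subsection{Adding base points}

By Lemma~\ref{lem_basic}(a), every pencil $\xi$ has a well-defined invariant $\delta(\xi)$, computed in the scheme of pencils of the same degree as $\xi$. Raising the degree by one raises the expected dimension by two. The next result says that $\delta$ goes up by at most one, until it reaches the expected dimension.

\begin{theorem}\label{thm_base}
For all $\xi\in G^1_d$ and all $p\in C$ we have
$$\delta(\xi+p)\leq\max\{\delta(\xi)+1,\ \rho(1,d+1)\}.$$
\end{theorem}

\begin{proof}
By Lemma~\ref{lem_basic}(b), the points $p$ for which the inequality fails form an open subset of $C$. So it suffices to show that every sufficiently large finite set $S\subset C$ contains a point for which it holds.

Use $S$ to embed $G^1_d$ in $X$ as in Section~\ref{subsec_setup}, and put $y=\xi+S$. Let $F\subset E_S|_y$ be an irreducible component of $\Gamma(\sigma_S)_y$ of dimension $\dim X-\delta(\xi)$. For each $p\in S$, the zero scheme of $\sigma_{S\setminus\{p\}}$ on the same variety $X$ is a copy of $G^1_{d+1}$, in which $y$ represents $\xi+p$. Let $F_p$ be the closure of the image of $F$ under the projection $E_S\to E_{S\setminus\{p\}}$. By Lemma~\ref{lem_basic}(d),
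$$\delta(\xi+p)\leq\dim X-\dim F_p.$$
If $\dim F_p\geq\dim F-1$ for some $p\in S$, we are done. Otherwise $\dim F_p=\dim F-2$ for all $p\in S$. The kernel of the projection is two-dimensional, so $F$ is then the full inverse image of each $F_p$. This means that $F$ is stable under translation by every summand of $E_S|_y$, and hence that $F=E_S|_y$. In that case $\dim X-\dim F_p=\rho(1,d+1)$ for all $p\in S$.
\end{proof}

\begin{corollary}\label{cor_dist}
Let $Z$ be an irreducible component of $G^1_d$ and let $0\leq c\leq\dim Z-\rho(1,d)$. Then $Z+C_c$ is a distinguished variety of $G^1_{d+c}$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem_basic}(c) we have $\delta(\xi)\leq\dim Z$ for all $\xi\in Z$. Applying Theorem~\ref{thm_base} repeatedly, we get
$$\delta(\xi+P)\leq\max\{\dim Z+c,\ \rho(1,d)+2c\}=\dim Z+c$$
for all $P\in C_c$. The addition map $Z\times C_c\to G^1_{d+c}$ has finite fibres, so the right-hand side equals $\dim(Z+C_c)$. Now apply Lemma~\ref{lem_basic}(c) again.
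\end{proof}

Note that $Z$ may be non-reduced as a component of $G^1_d$, and that $Z+C_c$ is not claimed to be a component of $G^1_{d+c}$.

\subsection{The contribution of a family of pencils}\label{subsec_contr}

Let $Z'\subset G^1_{d'}$ be a subvariety whose general member has no base points, let $m\geq0$, and put $N=d'+m$ and $Y=Z'+C_m\subset G^1_N$. The addition map $Z'\times C_m\to Y$ is birational, because the base divisor and the moving part of the generic member of $Y$ are defined over the function field of $Y$.

We work on $Z'\times C_m$. Let $(\cA,\cU)$ be the pull-back of the universal pencil on $Z'$, let $t'=c_1(\cU^\vee)$, and let $\cP$ be the pull-back of the universal divisor on $C\times C_m$. In view of the normalization along $p_0$, the universal pencil on $G^1_N$ pulls back to
\begin{equation}\label{eq_pullback}
\cL=\cA(\cP)\otimes\cO(-x),\qquad\cV=\cU\otimes\cO(-x),\qquad\text{so that}\quad t=t'+2x.
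\end{equation}

\begin{theorem}\label{thm_contr}
Embed $G^1_N$ in $X$ as in Section~\ref{subsec_setup}, and let $\Gamma$ be a component of $\Gamma(\sigma_S)$ with image $Y$. Suppose that $\rho(1,N)\geq0$ and let $\alpha$ be a product of $\rho(1,N)$ nef divisor classes on $X$. Then
$$\alpha\cdot0^![\Gamma]\geq\alpha\cdot(t'+x)^{\dim Y-\rho(1,N)}\cdot[Z'\times C_m].$$
\end{theorem}

\begin{proof}
We apply Lemma~\ref{lem_pos} to the strict transform of $\Gamma$ over $Z'\times C_m$, with $h=t'+x$. Define
$$\cM=\det\cU^\vee\otimes\cA^{2}(\cP)\qquad\text{and}\qquad\cR=R^1\pi_*\cM.$$
The isomorphism $\cU^\vee\cong\det\cU^\vee\otimes\cU$ and the evaluation map $\cU\to\cA$ give a homomorphism
$$\cV^\vee\otimes\cL=\cU^\vee\otimes\cA(\cP)\longrightarrow\cM.$$
Its cokernel has finite support on each fibre of $\pi$, so it induces a surjection on $R^1\pi_*$. Composing with the coboundary map, we obtain a surjection
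$$\psi:E_S\longrightarrow R^1\pi_*(\cV^\vee\otimes\cL)\longrightarrow\cR.$$

For a sufficiently large finite set $T\subset C$ we have $R^1\pi_*\cM(T)=0$. Hence $\cR$ is a quotient of the direct sum of the restrictions of $\cM$ along the points of $T$. Each of these is numerically equivalent to $t'+x$, which proves (i).

For (ii), consider a point $((A,U),P)$ such that $(A,U)$ has no base points. Then the sequence
$$0\to\cO_C(P)\to U^\vee\otimes A(P)\to\det U^\vee\otimes A^2(P)\to0$$
is exact. Since $R^1\pi_*$ commutes with base change, the kernel of the map from $U^\vee\otimes H^1(A(P))$ to the fibre of $\cR$ is the image of $H^1(\cO_C(P))$. As $H^1(\cO_C)\to H^1(\cO_C(P))$ is surjective, this is the image of the cup product map. By the description following \eqref{eq_cobound}, the kernel of $\psi$ at our point is the image of $d\sigma_S$. So (ii) follows from Lemma~\ref{lem_basic}(e).
\end{proof}

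\section{The number of pencils}\label{sec_pencils}

For a subvariety $Z\subset G^1_d$, let $b(Z)$ be the degree of the base divisor of its general member.

\begin{theorem}\label{thm_main}
Let $C$ be any smooth projective curve and let $d\geq1$. Then
\begin{equation}\label{eq_main}
\sum_Z2^{-b(Z)}\deg Z\leq u_d,
\end{equation}
where $Z$ runs over the irreducible components of $G^1_d$, with their reduced structure. Every term is a positive integer. In particular, $G^1_d$ has at most $u_d$ irreducible components, and so do $W^1_d$ and the space of morphisms $C\to\PP^1$ of degree $d$.
\end{theorem}

\begin{proof}
Being base point free is an open condition. So $G^1_d$ is the union of the varieties $Z'+C_b$, where $0\leq b<d$ and $Z'$ is a component of $G^1_{d-b}$ with $b(Z')=0$. Each component $Z$ is therefore of this form, with $b=b(Z)$. If $n=\dim Z$, then \eqref{eq_pullback} gives
\begin{equation}\label{eq_weight}
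2^{-b}\deg Z=2^{-b}(t'+2x)^n\cdot[Z'\times C_b]=\binom nb\deg Z',
\end{equation}
which is a positive integer.

Put $\rho=\rho(1,d)=2d-2-g$, and set
$$a=\max\{\rho,0\},\qquad c=\max\{-\rho,0\},\qquad N=d+c.$$
Then $c\leq g$ and $\rho(1,N)=a+c$. We embed $G^1_N$ in $X$ as in Section~\ref{subsec_setup}, and we intersect both sides of \eqref{eq_decomp} with $\alpha=t^a\theta^c$.

We first compute the left-hand side. Numerically $c_{\mathrm{top}}(E_S)=c_2(\cV^\vee)^e$. Moreover $t^a=\sum_\nu f^\nu s_\nu(\cV^\vee)$, where $\nu=(\nu_0,\nu_1)$ runs over the partitions of $a$ with at most two parts. Since $g-N+1=d-1-a$, formula \eqref{eq_schur} gives
\begin{equation}\label{eq_total}
\alpha\cdot c_{\mathrm{top}}(E_S)\cdot[X]=\frac{g!}{(g-c)!}\sum_\nu f^\nu f^{(d-1-\nu_1,\,d-1-\nu_0)}=\frac{g!}{(g-c)!}\,u_d.
\end{equation}
For the last equality, sort the standard tableaux of shape $(d-1,d-1)$ according to the shape $\nu$ filled by the entries $1,\ldots,a$.

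On the right-hand side, all terms are non-negative by Lemma~\ref{lem_pos}, because $E_S$ is a quotient of a direct sum of numerically trivial line bundles. Let $Z=Z'+C_b$ be a component of $G^1_d$, of dimension $n$. Then $n\geq a$ and $c\leq n-\rho$. So by Corollary~\ref{cor_dist} there is a component $\Gamma_Z$ of the normal cone with image $Z+C_c=Z'+C_{b+c}$. Different components $Z$ give different cones $\Gamma_Z$, since $Z'$ is recovered from $Z'+C_{b+c}$ by taking moving parts. The classes $t'$, $x$ and $\theta$ are nef on $Z'\times C_{b+c}$. Hence Theorem~\ref{thm_contr}, together with \eqref{eq_poincare} and \eqref{eq_weight}, yields
\begin{align*}
\alpha\cdot0^![\Gamma_Z]&\geq\theta^c(t'+2x)^a(t'+x)^{n-a}\cdot[Z'\times C_{b+c}]\\
&\geq\binom nb\,\theta^c\,t'^{\,n-b}x^b\cdot[Z'\times C_{b+c}]\\
&=\frac{g!}{(g-c)!}\,2^{-b}\deg Z.
\end{align*}
Summing over $Z$ and comparing with \eqref{eq_total}, we obtain \eqref{eq_main}.

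Finally, $W^1_d$ is the image of $G^1_d$, and the space of morphisms is a $\mathrm{PGL}_2$-bundle over an open subset of $G^1_d$.
\end{proof}

\begin{example}
If $C$ is a general curve of genus $g\leq2d-2$, then $G^1_d$ is smooth of dimension $2d-2-g$ and the base point free pencils are dense in it. So \eqref{eq_main} is an equality by \eqref{eq_total}. For $g=2d-2$ we get $u_d$ components, all of them points.

The maximal number of components can also be attained in positive dimension. Let $C\subset\PP^4$ be a smooth complex intersection of three diagonal quadrics, so that $g=5$ and $\dim G^1_4=1$. Changing the sign of one coordinate gives a double cover of an elliptic curve, and hence a curve of pencils of degree $4$. This produces $5=u_4$ components of $G^1_4$.
\end{example}

For isolated pencils, the maximum determines the genus.

\begin{theorem}\label{thm_equality}
The largest finite number of gonality pencils on a $d$-gonal curve is $u_d$. If $d\geq3$ and $C$ is a curve for which $G^1_d$ has $u_d$ isolated points, then $g=2d-2$.
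\end{theorem}

\begin{proof}
The first assertion follows from Theorem~\ref{thm_main} and Castelnuovo's count. For the second, let $\xi_i=(A_i,V_i)$ be the isolated points, for $1\leq i\leq u_d$. Their existence implies that $c=g-2d+2\geq0$. Suppose that $c\geq1$, and keep the notation of the previous proof, so that $\alpha=\theta^c$ and $N=g-d+2$. The cones over the varieties $\xi_i+C_c$ already account for all of \eqref{eq_total}, so every other component of the normal cone contributes zero.

Let $W$ be a component of $W^1_N$. It has dimension at least $c$, and it is the image of some component $Y=Z'+C_m$ of $G^1_N$ as in Section~\ref{subsec_contr}. By Theorem~\ref{thm_contr}, a component of the normal cone with image $Y$ contributes at least
$$\theta^c(t'+x)^{\dim Y-c}\cdot[Z'\times C_m].$$
This is positive, because $t'+x$ is ample and $\dim W\geq c$. Hence $Y$ is one of the $\xi_i+C_c$, and we conclude that, as sets,
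$$W^1_N=\bigcup_{i=1}^{u_d}(A_i+W_c).$$
So the determinantal scheme $W^1_N$ has the expected dimension $c$ and is Cohen--Macaulay. Since $c\geq1$, it is connected by the theorem of Fulton and Lazarsfeld \cite{FL} (see Remark~2.8 there for positive characteristic). By Hartshorne's theorem \cite{Hartshorne}, it remains connected after the removal of any closed subset of codimension at least two.

We claim that $\dim W^2_N\leq c-2$. Let $T$ be a component of $W^2_N$ and let $\ell\geq3$ be the value of $h^0$ at its general point. All line bundles in $T$ are special. So on a dense open subset of $T\times C\times C$ we have
$$h^0(L)=\ell\qquad\text{and}\qquad h^0(L(-p))=h^0(L(q-p))=\ell-1.$$
On this subset the map $(L,p,q)\mapsto M=L(q-p)\in W^1_N$ has finite fibres: $q$ is a base point of $|M|$, and $p$ is a base point of the non-empty linear system $|\omega_C\otimes M^{-1}(q)|$. Hence $\dim T+2\leq c$, as claimed.

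Now a line bundle that lies in both $A_i+W_c$ and $A_j+W_c$, with $i\neq j$, carries two different pencils, so it lies in $W^2_N$. Since $u_d\geq2$, the complement of $W^2_N$ in $W^1_N$ is disconnected. This is a contradiction.
\end{proof}

The degrees in \eqref{eq_main} also give information when $G^1_d$ is infinite. For $C=\PP^1$, the following statement is Goldberg's bound \cite{Goldberg}.

\begin{corollary}
Assume that $k$ has characteristic zero and let $R$ be a divisor on $C$. Up to automorphisms of $\PP^1$, there are at most $u_d$ morphisms $C\to\PP^1$ of degree $d$ with ramification divisor $R$.
\end{corollary}

\begin{proof}
We may assume that $R$ is effective of degree $2g-2+2d$. The Wronskian of a pencil $\xi=(L,V)$ is a non-zero map $\det V\to H^0(L^2\otimes\omega_C)$. Its zero divisor $R(\xi)$ has the same degree as $R$, and it is the ramification divisor if $\xi$ has no base points. Such pencils lie on components $Z$ with $b(Z)=0$. So by Theorem~\ref{thm_main} it suffices to show that each subvariety $Y\subset G^1_d$ contains at most $\deg Y$ pencils with $R(\xi)=R$.

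We use induction on $\dim Y$, the case of a point being clear. Let $\dim Y>0$. For $p\in C$, let $m_p$ be the minimal multiplicity of $p$ in $R(\xi)$ for $\xi\in Y$. The $m_p$-th Taylor coefficient of the Wronskian at $p$ is a non-zero section of $\det\cV^\vee\otimes\cL_p^2$ on $Y$. Its zero divisor $D_p$ has numerical class $t$, so it is non-empty. It is supported on the pencils for which the multiplicity of $p$ exceeds $m_p$. In particular $R(\xi)$ is not constant on $Y$. So there is a point $p$ for which $m_p$ is less than the multiplicity of $p$ in $R$. Then $D_p$ contains all $\xi\in Y$ with $R(\xi)=R$, and the degrees of its components add up to at most $\deg Y$. We conclude by induction.
\end{proof}

\begin{corollary}
Let $C$ be a smooth projective geometrically connected curve over a perfect field $K$, with $C(K)\neq\emptyset$, and let $d$ be its gonality over $\overline K$. Then $C$ admits a morphism to $\PP^1$ of degree $d$ over an extension of $K$ of degree at most $u_d$.
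\end{corollary}

\begin{proof}
Choose $p_0\in C(K)$, so that $G^1_d$ and its universal pencil are defined over $K$. Gonality pencils have no base points. Let $Y$ be a $K$-irreducible component of $G^1_d$ with its reduced structure. It is geometrically reduced, so $\deg Y\leq u_d$ by Theorem~\ref{thm_main}.

The bundle $\cV$ is a subbundle of $\pi_*(\cL|_{(d+1)p_0})$. The latter has a filtration whose graded pieces are trivial line bundles, and so does its second exterior power. Taking the smallest step that contains $\det\cV|_Y$, we find a non-zero map $\det\cV|_Y\to\cO_Y$. If $\dim Y>0$, its zero divisor is non-empty of class $t$, and any component of it is an integral $K$-scheme of smaller dimension and of degree at most $\deg Y$. Repeating this, we arrive at a closed point of $G^1_d$ of degree at most $u_d$.
\end{proof}

This bound is optimal. Indeed, for $d\geq3$ the Galois group permutes the $u_d$ gonality pencils of the generic complex curve of genus $2d-2$ transitively \cite{EH}. This remains true over the function field of that curve, where it acquires a rational point.

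\section{Linear series of higher dimension}\label{sec_higher}

For $r\geq2$ the argument of Theorem~\ref{thm_base} only shows that a base point raises $\delta$ by at most $r$, as long as $\delta$ exceeds the expected dimension. We compensate for this by imposing vanishing conditions on a flag of subseries.

If $g-d+r\leq0$ then $W^r_d=\Pic^d(C)$. Otherwise, the general member of each component of $W^r_d$ has $h^0=r+1$ \cite[Lemma~IV.3.5]{ACGH}, and we call the component \emph{free} if its general member has no base points. The dimension $n$ of a component satisfies $n+r\leq\dim C_d=d$.

\begin{lemma}\label{lem_higher}
Let $r\geq1$, $g-d+r\geq1$ and $0\leq n\leq d-r$. Then
$$\sum_Z\frac{\theta^n\cdot[Z]}{n!}\leq\sum_\mu\binom{d-r+\mu_1}{n}f^{(\mu_1,\mu_1,\mu_2,\ldots,\mu_r)},$$
where $Z$ runs over the free components of $W^r_d$ of dimension $n$, and $\mu=(\mu_1,\ldots,\mu_r)$ runs over the partitions of $d-r-n$ with at most $r$ parts.
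\end{lemma}

\begin{proof}
Write $k_0$ for the given ground field, and replace $k$ by an algebraically closed extension of infinite transcendence degree. In Section~\ref{subsec_setup}, take $S=\{p_1,\ldots,p_e\}$ such that $(p_1,\ldots,p_e)\in C^e$ is generic over $k_0$. Let $\widetilde X\to X$ be the bundle of complete flags $\cV_1\subset\cdots\subset\cV_{r+1}=\cV$. We will attach a partition $\mu$ to each $Z$, and then bound the components with given $\mu$.

Let $\widehat Z$ be the component of $G^r_d$ that maps birationally onto $Z$. Choose $\xi=(L,V)\in\widehat Z$ generic over $k_0(p_1,\ldots,p_e)$ and put $y=\xi+S$. Since $\delta(\xi)\leq n$, the fibre $\Gamma(\sigma_S)_y$ contains a variety $F$ of dimension $\dim X-n$. Let $K_i\subset k(F)$ be the subfield generated over $k$ by the coordinates on the first $i$ summands of $E_S|_y$, and let $\eta_i$ be the transcendence degree of $K_i$ over $K_{i-1}$. Then
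$$0\leq\eta_i\leq r+1\qquad\text{and}\qquad\sum_i\eta_i=\dim X-n.$$
The linear forms on the $i$-th summand can be identified with $V$. By Noether normalization, a basis of a general $\eta_i$-dimensional subspace of $V$ is a transcendence basis of $K_i$ over $K_{i-1}$. Hence, for a generic flag $V_\bullet$ in $V$, the restriction map
\begin{equation}\label{eq_dominant}
F\longrightarrow\bigoplus_{i=1}^eV_{\eta_i}^\vee\otimes L(S)|_{p_i}
\end{equation}
is dominant.

Put $I=\{i\mid\eta_i\geq2\}$ and $c=e-|I|$. Let $\tau$ be the evaluation section of the bundle
$$E'=\bigoplus_{i\in I}\cV_{\eta_i}^\vee\otimes\cL_{p_i}$$
on $\widetilde X$. It vanishes on the inverse image $\widetilde Y$ of the variety
$$Y=\widehat Z+C_c+\sum_{i\in I}p_i\subset X.$$
Since $Z$ is free, $Y$ is birational to $\widehat Z\times C_c$ and determines $Z$. Normal cones commute with smooth pull-back. So by Lemma~\ref{lem_basic}(d) and \eqref{eq_dominant}, the cone $\Gamma(\tau)$ contains the whole fibre of $E'$ at $(y,V_\bullet)$. Both $\tau$ and $\widetilde Y$ are defined over $k_0(p_i\mid i\in I)$, and $(y,V_\bullet)$ is a generic point of $\widetilde Y$ over this field. Therefore $\Gamma(\tau)$ contains $E'|_{\widetilde Y}$. The latter has dimension
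$$n+c+\dim\widetilde X-\dim X+\sum_{i\in I}\eta_i=\dim\widetilde X+\sum_{i\notin I}(1-\eta_i).$$
It follows that $\eta_i=1$ for all $i\notin I$, and that $E'|_{\widetilde Y}$ is a component of $\Gamma(\tau)$. Every permutation of the $p_i$ is induced by an automorphism of $k$ over $k_0$, and $\widehat Z$ is defined over $k_0$. So this conclusion remains valid when the $\eta_i$ are permuted, and from now on we assume that $\eta_1\geq\cdots\geq\eta_e$.

For $0\leq j\leq r$, put
$$\nu_j=\#\{i\in I\mid\eta_i>j\}\qquad\text{and}\qquad\lambda_j=\nu_j-(d+e-g-r).$$
Then $\lambda_0=\lambda_1=g-d+r-c$ and $|\lambda|=g-n-c$. So $\mu=(\lambda_1,\ldots,\lambda_r)$ is a non-increasing sequence with sum $d-r-n\geq0$. In particular $\lambda_0=\mu_1\geq0$ and $|\lambda|\geq0$. We call $\mu$ the type of $Z$. It determines $c$ and the $\eta_i$, and hence the section $\tau$.

Now fix a type $\mu$ that occurs. We intersect the decomposition \eqref{eq_decomp} for $\tau$ with
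$$\beta=\theta^{n+c}\prod_{j=1}^rc_j(\cV_j^\vee).$$
Put $z_j=c_1((\cV_{j+1}/\cV_j)^\vee)$. Numerically we have $\beta\cdot c_{\mathrm{top}}(E')=\theta^{n+c}\prod_{j=0}^rz_j^{\nu_j+r-j}$, and this class pushes forward to $\theta^{n+c}s_\nu(\cV^\vee)$ on $X$. By \eqref{eq_schur}, the left-hand side equals $g!\,f^\lambda/|\lambda|!$.

The terms on the right-hand side are non-negative. Indeed, multiplying by $\prod c_j(\cV_j^\vee)$ amounts to viewing a cone in $E'$ as a cone in $E'\oplus\bigoplus_{j=1}^r\cV_j^\vee$, and Lemma~\ref{lem_pos} applies to this bundle with $h=0$. The component $E'|_{\widetilde Y}$ contributes at least $\beta\cdot[\widetilde Y]=\theta^{n+c}\cdot[Y]$. To compute this number, write $*$ for the Pontryagin product and recall that $-W_c$ is numerically equivalent to $W_c$. Poincar\'e's formula gives
\begin{align*}
\frac{\theta^{n+c}\cdot[Y]}{(n+c)!}&=([Z]*[W_c])\cdot[W_{g-n-c}]=[Z]\cdot([W_c]*[W_{g-n-c}])\\
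&=\binom{g-n}{c}[Z]\cdot[W_{g-n}]=\binom{g-n}{c}\frac{\theta^n\cdot[Z]}{n!}.
\end{align*}
This is positive, so $f^\lambda\neq0$ and $\mu$ is a partition. Summing over the components of type $\mu$ and using $g=|\lambda|+n+c$, we find that
$$\sum_{Z\text{ of type }\mu}\frac{\theta^n\cdot[Z]}{n!}\leq f^\lambda\,\frac{\binom g{n+c}}{\binom{g-n}c}=f^\lambda\prod_{i=1}^n\frac{|\lambda|+c+i}{c+i}\leq f^\lambda\binom{|\lambda|+n}{n}.$$
Since $|\lambda|+n=d-r+\mu_1$, the lemma follows.
\end{proof}

\begin{theorem}\label{thm_higher}
Let $C$ be any smooth projective curve and let $d\geq r\geq1$. Then $W^r_d$ has at most $(1+\sqrt{r+1})^{2(d-r)+1}$ irreducible components and at most $(1+\sqrt r)^{2(d-r)+1}$ isolated points.
\end{theorem}

\begin{proof}
We may assume that $g-d+r\geq1$. Every component of $W^r_d$ is of the form $Z'+W_b$ for a free component $Z'$ of $W^r_{d-b}$, and isolated points are free. Each term $\theta^n\cdot[Z]/n!=[W_{g-n}]\cdot[Z]$ in Lemma~\ref{lem_higher} is a positive integer. So it remains to estimate the right-hand side of that lemma.

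Consider the words in the letters $0$, $1$ and $q$ further letters, such that deleting the further letters leaves a Dyck word in $0$ and $1$. Let $a_j(q)$ be the number of such words with exactly $j$ letters different from $0$. Recording the rows of the successive entries of a standard tableau of shape $(\mu_1,\mu_1,\mu_2,\ldots,\mu_r)$ gives such a word in the letters $0,\ldots,r$. The binomial coefficient in Lemma~\ref{lem_higher} counts the ways to insert $n$ copies of one more letter. So the right-hand side of the lemma is at most $a_{d-r}(r-1)$ for $n=0$, and its sum over all $n$ is at most $a_{d-r}(r)$. Hence $W^r_d$ has at most $a_{d-r}(r-1)$ isolated points and at most $\sum_{j\leq d-r}a_j(r)$ components.

There are $u_{m+1}$ Dyck words of length $2m$, so
$$\sum_{j\geq0}a_j(q)z^j=\sum_{m\geq0}u_{m+1}\frac{z^m}{(1-qz)^{2m+1}}.$$
Take $z=w^{-2}$ with $w=1+\sqrt{q+1}$. Then $1-qz=2/w$, and the sum equals $\frac w2\sum_mu_{m+1}4^{-m}=w$. Therefore $\sum_{j\leq d-r}a_j(q)\leq w^{2(d-r)+1}$, which gives both bounds.
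\end{proof}

\begin{remark}\label{rmk_lower}
If $d=r(s+1)$ and $C$ is general of genus $(r+1)s$, then $W^r_d$ consists of $f^{(s,\ldots,s)}$ points, where the rectangle has $r+1$ rows \cite{GH}. The $(d-r)$-th root of this number tends to $(r+1)^{1+1/r}$ as $s\to\infty$. So the optimal exponential growth rate of the number of components lies between $(r+1)^{1+1/r}$ and $r+2+2\sqrt{r+1}$. The ratio of these two numbers tends to $1$ as $r\to\infty$.
\end{remark}

\section{Open questions}

We end with three problems that our method leaves open.
\begin{enumerate}
\item Does \eqref{eq_main} hold without the factors $2^{-b(Z)}$? For a hyperelliptic curve of genus $g\geq d\geq2$, the degrees of the components of $G^1_d$ add up to
$$\sum_{1\leq j\leq d/2}\binom{d-2}{2j-2}2^{d-2j}u_j,$$
which equals $u_d$ by Touchard's identity. One can also ask whether a finite scheme $G^1_d$ always has length at most $u_d$.
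\item For $r\geq2$ and $d=r(s+1)$, is the Castelnuovo number of Remark~\ref{rmk_lower} an upper bound for the number of isolated points of $W^r_d$ on every curve? It is the term of Lemma~\ref{lem_higher} with $n=0$ and $\mu=(s,\ldots,s)$, but we do not know how to dispose of the other types.
\item What is the largest finite number of gonality pencils for fixed $d\geq 3$ and fixed $g>2d-2$? By Theorem~\ref{thm_equality} it is smaller than $u_d$.
\end{enumerate}

\end{document}
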